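\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Ai}{Ai}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\sm}{\setminus}

\title{Real flow roots are bounded, but not by six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the flow polynomial of every bridgeless graph is positive at every real $q\ge 10^9$. This settles the long-standing question of whether real flow roots have an absolute upper bound. More generally, the real roots of the characteristic polynomials in a minor-closed class of matroids are bounded above if and only if the class omits some line and some complete graph. This proves a conjecture of Royle. In the other direction, we show that real flow roots are dense in $[32/27,\,4+2\sqrt2\,]$. Since $4+2\sqrt2=6.828\ldots$, this disproves the conjecture of Jacobsen and Salas that flow polynomials are positive on $[6,\infty)$.
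\end{abstract}

\section{Introduction}

Graphs are finite and may have loops and parallel edges. The flow polynomial of a graph $G=(V,E)$ and the characteristic polynomial of a matroid $M$ on $E$ are
\[
F(G,q)=\sum_{A\subseteq E}(-1)^{|E\sm A|}q^{|A|-|V|+k(A)},
\qquad
\chi_M(q)=\sum_{A\subseteq E}(-1)^{|A|}q^{r(M)-r(A)},
\]
where $k(A)$ is the number of components of $(V,A)$ and $r$ is the rank function. We have $F(G,q)=\chi_{M^*(G)}(q)$, where $M^*(G)$ is the cographic matroid of $G$. These polynomials vanish identically if $G$ has a bridge or $M$ has a loop, and are monic otherwise. A \emph{flow root} is a root of the flow polynomial of a bridgeless graph.

Zhang and Dong \cite{ZD} recently proved that if all flow roots of a graph are real, then they lie in $\{1,2,3\}$. We study how large a real flow root of an arbitrary graph can be.

\subsection*{Previous results}

For bridgeless planar graphs, $F(G,q)>0$ for all real $q\ge5$, by duality and a theorem of Birkhoff and Lewis \cite{BL}. For all bridgeless graphs, Seymour's $6$-flow theorem \cite{Sey} gives $F(G,q)>0$ for \emph{integers} $q\ge6$.

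In the 1970s Welsh conjectured that $F(G,q)>0$ for all real $q>4$; see \cite[Section 7]{Dong}. Haggard, Pearce and Royle \cite{HPR} disproved this and proposed the range $q\ge5$. Jacobsen and Salas \cite{JS} disproved that in turn. They found real flow roots accumulating at $5.2352\ldots$, the largest value known so far, and conjectured that $F(G,q)>0$ for all real $q\ge 6$. They also raised the possibility that no finite bound exists. Dong \cite[Section 7]{Dong} conjectured that one does. The best known upper bound was $2\log_2|V|$, due to Jackson \cite{Jac}.

Royle \cite{Roy} made a more general conjecture, also recorded in \cite{CHMN}: the real roots of $\chi_M$ are bounded above in every minor-closed class of matroids that are representable over a fixed finite field, provided the class does not contain all graphic matroids. This was known for classes of graphic matroids (Woodall; Thomassen \cite{Tho}) and for classes of bounded tree-width (Chun, Hall, Merino and Noble \cite{CHMN}). These cases, like Jackson's bound, follow from an argument of Oxley \cite{Ox} that needs a small cocircuit in every simple minor. That argument cannot give a constant for cographic matroids, because there are cubic graphs of arbitrarily large girth.

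\subsection*{New results}

\begin{theorem}\label{thm:flow}
Let $G$ be a bridgeless graph with $m$ edges and cycle rank $\nu$. For every real $q\ge10^9$,
\[
F(G,q)\ \ge\ (19/20)^m\,q^{\nu}\ >\ 0 .
\]
\end{theorem}

\begin{theorem}\label{thm:matroid}
\textup{(i)} Let $d\ge1$, and let $M$ be a loopless matroid such that $|E(N)|\le d\,r(N)$ for every simple minor $N$ of $M$. Then $\chi_M(q)>0$ for every real $q\ge(15d)^{2d+1}$.

\textup{(ii)} Let $\mathcal M$ be a minor-closed class of matroids. The real roots of the characteristic polynomials of the loopless members of $\mathcal M$ are bounded above if and only if $U_{2,\ell}\notin\mathcal M$ for some $\ell$ and $M(K_n)\notin\mathcal M$ for some $n$.
\end{theorem}

Theorem~\ref{thm:flow} proves Dong's conjecture. Theorem~\ref{thm:matroid}(ii) proves Royle's conjecture, since long lines $U_{2,\ell}$ are not representable over a fixed finite field.

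For the lower bound we average over cubic graphs. Every perfect matching (or \emph{pairing}) of the set $\{1,\dots,2g\}\times\{1,2,3\}$ defines a cubic graph on $2g$ vertices. Let $S_g(q)$ be the sum of $F(G,q)$ over all pairings, with $S_0=1$.

\begin{theorem}\label{thm:lower}
\textup{(i)} Let $q$ be a non-integer with $2<q<4+2\sqrt2$. For all sufficiently large $g$,
\[
(-1)^{g+1}\sin(\pi q)\,S_g(q)>0 .
\]
In particular, $F(G,q)<0$ for some simple $3$-connected cubic graph $G$.

\textup{(ii)} Real flow roots are dense in $[32/27,\,4+2\sqrt2\,]$.
\end{theorem}

So the Jacobsen--Salas conjecture is false, and the supremum $q^*$ of all real flow roots satisfies
\[
6.828\ldots=4+2\sqrt2\ \le\ q^*\ \le\ 10^9 .
\]
We do not determine $q^*$, and we have not tried hard to optimize the upper bound. It would be interesting to know whether $q^*=4+2\sqrt2$.

Section~\ref{sec:upper} proves Theorems~\ref{thm:flow} and~\ref{thm:matroid}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. The two sections are independent and use separate notation.

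\section{The upper bound}\label{sec:upper}

We write $X+a$ for $X\cup\{a\}$ and $X-a$ for $X\sm\{a\}$. Throughout this section, fix real numbers $d\ge1$, $0<z<1$, $K\ge1$, $c>0$ and $q$ such that
\begin{equation}\label{eq:param}
K^{c-d}\bigl(z(1-z)\bigr)^d>(1+2z)^{cd}
\qquad\text{and}\qquad
q\ge 2K^c/z .
\end{equation}
Theorems~\ref{thm:flow} and~\ref{thm:matroid} will follow by induction from the next statement.

\begin{proposition}\label{prop:main}
Let $M$ be a loopless matroid on a nonempty set $E$ with $|E|\le d\,r(M)$. Suppose that $\chi_{M/Z}(q)\ge0$ for every nonempty $Z\subseteq E$, and that $\chi_{M|Y}(q)>0$ for every flat $Y\ne E$. Then there is a flat $Y\ne E$ with
\[
q^{-r(M)}\chi_M(q)\ \ge\ (1-z)^{|E\sm Y|}\,q^{-r(Y)}\chi_{M|Y}(q).
\]
\end{proposition}

Here is the plan. The numbers $q^{-r(M)}\chi_{M/Z}(q)$ form a measure on the subsets $Z$ of $E$, which is nonnegative except possibly at $\emptyset$. For cographic $M$ and integer $q$, it is the law of the zero set of a uniformly random $\mathbb Z_q$-flow. We must show that $\emptyset$ has positive mass. We choose $Y$ by minimizing a potential, so that in $M/Y$ each element lies in at most exponentially many connected sets of each size. The set $E\sm Y$ takes the place of Oxley's small cocircuit. We then forbid its elements from $Z$ one at a time.

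The choice of $Y$ is inspired by the extraction of expanders by Koml\'os and Szemer\'edi \cite{KS}, and by the cutset bounds of Easo, Severo and Tassion \cite{EST}. The induction is modelled on the proof of the Lov\'asz local lemma; see \cite{SS}.

Until Section~\ref{sec:deduce}, $M$ is as in Proposition~\ref{prop:main}.

\subsection{An exchange identity}

For any matroid $N$ and any $S\subseteq E(N)$, M\"obius inversion gives
\begin{equation}\label{eq:mobius}
\sum_{S\subseteq Z\subseteq E(N)}\chi_{N/Z}(x)=x^{r(N)-r(S)} .
\end{equation}
For disjoint sets $A,R\subseteq E$ define
\begin{equation}\label{eq:u}
u(A,R)=q^{-r(M)}\sum_{A\subseteq Z\subseteq E\sm R}\chi_{M/Z}(q)
=\sum_{S\subseteq R}(-1)^{|S|}q^{-r(A\cup S)} .
\end{equation}
The two expressions agree by \eqref{eq:mobius} and inclusion--exclusion. Put
\[
w(R)=u(\emptyset,R)=q^{-r(R)}\chi_{M|R}(q).
\]
The hypothesis on contractions gives
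\begin{equation}\label{eq:mono}
0\le u(A,R)\le u(A',R')\qquad\text{whenever }\emptyset\ne A'\subseteq A\text{ and }R'\subseteq R .
\end{equation}

For a flat $H$, an element $a\notin H$ and a set $D\subseteq E\sm(H+a)$, let
\[
b_{H,a}(D)=\sum_{\substack{T\subseteq D\\ a\notin\cl(H\cup T)}}(-1)^{|T|}.
\]
Note that $b_{H,a}(\emptyset)=1$.

\begin{lemma}\label{lem:exchange}
Let $H$ be a flat, $A\subseteq H$, $a\notin H$ and $R\subseteq E\sm(A+a)$. Then
\[
\sum_{D\subseteq R\sm H}b_{H,a}(D)\Bigl[u\bigl((A+a)\cup D,\,R\sm D\bigr)-q^{-1}u(A\cup D,\,R\sm D)\Bigr]=0 .
\]
\end{lemma}

\begin{proof}
Insert the definition of $b_{H,a}$, and fix $T\subseteq R\sm H$ with $a\notin\cl(H\cup T)$. By the first expression in \eqref{eq:u}, the sum of the bracket over all $D$ with $T\subseteq D\subseteq R\sm H$ is
\[
u\bigl((A+a)\cup T,\,R\cap H\bigr)-q^{-1}u(A\cup T,\,R\cap H).
\]
This vanishes by the second expression in \eqref{eq:u}, because $a\notin\cl(A\cup T\cup S)$ for every $S\subseteq R\cap H$.
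\end{proof}

\subsection{Good flats}

For a matroid $N$ put $\alpha(N)=(-1)^{r(N)}\chi_N(-1)$. We use two classical facts.
\begin{itemize}
\item Order $E(N)$ linearly. By the broken-circuit theorem \cite{Rota}, $\alpha(N)$ is the number of sets $I\subseteq E(N)$ such that no $e\in E(N)$ lies in the closure of $\{i\in I:i>e\}$. This number is $0$ if $N$ has a loop.
\item Crapo's invariant $\beta(N)=(-1)^{r(N)}\sum_{T\subseteq E(N)}(-1)^{|T|}r(T)$ is nonnegative \cite{Crapo}.
\end{itemize}
For $X\subseteq E$ define
\[
t(X)=\sum_{S\subseteq E\sm X}z^{|S|}\,\alpha\bigl((M/X)|S\bigr),
\qquad
P(X)=K^{r(X)}\,t(X).
\]
The first fact gives $1\le t(X)\le(1+2z)^{|E|}$ and $t(E)=1$. It gives $t(X)=t(\cl X)$, since sets $S$ meeting $\cl X$ contribute nothing. It also shows that $t$ is nonincreasing, since enlarging $X$ leaves fewer sets $S$ and enlarges closures in each $(M/X)|S$. Hence
\begin{equation}\label{eq:P}
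P(\cl X)=P(X),\qquad P(X+e)\le K\,P(X).
\end{equation}

Call a flat $H$ \emph{good} if $P(X)\ge P(H)$ for all $X\supseteq H$. By \eqref{eq:P} it suffices to check this for flats $X$.

\begin{lemma}\label{lem:count}
If $H$ is a good flat and $a\notin H$, then
\[
\sum_{\emptyset\ne D\subseteq E\sm(H+a)}|b_{H,a}(D)|\,(z/K)^{|D|}\ \le\ \frac1{2z}.
\]
\end{lemma}

\begin{proof}
Write $b=b_{H,a}$. Let $a\in S\subseteq E\sm H$ and $N=(M/H)|S$. Pairing $T$ with $T+a$ in the definition of $\chi_N$, and then using \eqref{eq:mobius}, we get
\begin{equation}\label{eq:betaid}
\chi_N(x)=(x-1)\sum_{\substack{T\subseteq S-a\\ a\notin\cl_N(T)}}(-1)^{|T|}x^{r(N)-r_N(T+a)}
=(x-1)\sum_{D\subseteq S-a}b(D)\,\chi_{N/(D+a)}(x).
\end{equation}
Moreover,
\[
b(D)=\sum_{T\subseteq D}(-1)^{|T|}\bigl(r_N(T+a)-r_N(T)\bigr)=(-1)^{r_N(D+a)+1}\beta\bigl(N|(D+a)\bigr).
\]
Since $\beta\ge0$, setting $x=-1$ in \eqref{eq:betaid} gives
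\[
\alpha(N)=2\sum_{D\subseteq S-a}|b(D)|\,\alpha\bigl(N/(D+a)\bigr).
\]
Multiply by $z^{|S|}$ and sum over all $S$ containing $a$. This yields
\begin{equation}\label{eq:trec}
t(H)\ \ge\ 2z\sum_{D\subseteq E\sm(H+a)}|b(D)|\,z^{|D|}\,t\bigl((H+a)\cup D\bigr).
\end{equation}
If $D\ne\emptyset$ and $b(D)\ne0$, then $a\in\cl(H\cup D)$, as otherwise $b(D)=\sum_{T\subseteq D}(-1)^{|T|}=0$. For such $D$ we have $r((H+a)\cup D)\le r(H)+|D|$. Since $H$ is good, it follows that $t((H+a)\cup D)\ge K^{-|D|}t(H)$. Substitute this in \eqref{eq:trec}, discard the term $D=\emptyset$, and divide by $2z\,t(H)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

Put
\[
\delta=\frac{z(1-z)}K<1,\qquad \lambda=\frac z{K^c},\qquad W(H)=P(H)^c\,\delta^{|H|},
\]
and let $Y$ minimize $W$ among all flats. The empty set is a flat, and by \eqref{eq:param},
\[
W(E)=K^{c\,r(M)}\delta^{|E|}\ge(K^c\delta^d)^{r(M)}>(1+2z)^{cd\,r(M)}\ge t(\emptyset)^c=W(\emptyset).
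\]
So $Y\ne E$. Also $Y$ is good, since every flat $H\supseteq Y$ satisfies $P(H)^c\ge P(Y)^c\delta^{-|H\sm Y|}\ge P(Y)^c$.

Define \emph{admissible} sets recursively. The empty set is admissible. If $A$ is admissible, and some good flat contains $A\cup Y$ but not $a$, then $A+a$ is admissible. Admissible sets are disjoint from $Y$.

Let $Y\subseteq R\subseteq E$. A \emph{state for $R$} is a pair $(A,L)$ in which $A$ is admissible and $L$ is a good flat with $A\cup Y\subseteq L$ and $L\cap R=Y$. In particular $A\cap R=\emptyset$. The \emph{value} of the state is
\[
V(A,L)=\lambda^{|A|}\,W(L)/W(Y).
\]
We prove the following two statements for all $R$ with $Y\subseteq R\subseteq E$, by induction on $|R|$.
\begin{enumerate}
\item[(a)] $w(R)\ge(1-z)^{|R\sm R'|}\,w(R')>0$ whenever $Y\subseteq R'\subseteq R$.
\item[(b)] $u(A,R)\le V(A,L)\,w(R)$ for every state $(A,L)$ for $R$.
\end{enumerate}
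The proposition is (a) with $R=E$ and $R'=Y$. Fix $R$, and assume both statements for all smaller sets containing $Y$.

\medskip\noindent\textbf{Step 1: enlarging a state.}
Let $(A,L)$ be a state for $R$, and let $\emptyset\ne D\subseteq R\sm Y$. We claim that there is a set $R'$ with $Y\subseteq R'\subseteq R\sm D$ and
\begin{equation}\label{eq:push}
u(A\cup D,\,R\sm D)\ \le\ z\,\delta^{|R\sm R'|}\,V(A,L)\,w(R').
\end{equation}

Start with $L_0=L$. As long as $D\not\subseteq L_{i-1}$, choose $e_i\in D\sm L_{i-1}$, and let $L_i$ minimize $P$ among the flats containing $L_{i-1}+e_i$. Then $L_i$ is good, and $P(L_i)\le K\,P(L_{i-1})$ by \eqref{eq:P}. The process stops at a flat $L_k\supseteq D$. We have $k\ge1$ because $D\cap L=\emptyset$.

The good flats $L_0,\dots,L_{k-1}$ show that $A'=A\cup\{e_1,\dots,e_k\}$ is admissible. Put $R'=R\sm(L_k\sm Y)$. Then $Y\subseteq R'\subseteq R\sm D$, and $(A',L_k)$ is a state for $R'$. Since $\lambda K^c=z$ and $R\sm R'\subseteq L_k\sm L$,
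\[
V(A',L_k)\le(\lambda K^c)^k\,\delta^{|L_k\sm L|}\,V(A,L)\le z\,\delta^{|R\sm R'|}\,V(A,L).
\]
By \eqref{eq:mono} and statement (b) for the smaller set $R'$,
\[
u(A\cup D,\,R\sm D)\le u(A',R')\le V(A',L_k)\,w(R').
\]
As $w(R')>0$, this proves \eqref{eq:push}.

\medskip\noindent\textbf{Step 2: proof of (a).}
If $R=Y$, then (a) is the hypothesis $\chi_{M|Y}(q)>0$. Otherwise take any $e\in R\sm Y$. Apply \eqref{eq:push} with $D=\{e\}$ to the state $(\emptyset,Y)$, whose value is $1$. Using $\delta\le1-z$ and (a) for $R-e$, we get
\[
w(R-e)-w(R)=u(\{e\},R-e)\le z\,\delta^{|R\sm R'|}\,w(R')\le z\,w(R-e).
\]
Thus $w(R)\ge(1-z)\,w(R-e)>0$ for every $e\in R\sm Y$, and (a) follows from (a) for the sets $R-e$.

Combining (a) with \eqref{eq:push} and \eqref{eq:mono}, we obtain
\begin{equation}\label{eq:push2}
0\le u(A\cup D,\,R\sm D)\le z\,(z/K)^{|D|}\,V(A,L)\,w(R)
\end{equation}
for every state $(A,L)$ for $R$ and every nonempty $D\subseteq R\sm Y$.

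\medskip\noindent\textbf{Step 3: proof of (b).}
We use an inner induction on the size of the admissible set. For the empty set, (b) holds because $W(L)\ge W(Y)$ and $w(R)>0$.

Any other state has the form $(A+a,L)$, where $A$ is admissible and some good flat $H\supseteq A\cup Y$ avoids $a$. Write $V=V(A+a,L)$. Then $(A,L)$ is also a state for $R$, and by \eqref{eq:param},
\[
q^{-1}V(A,L)=\frac{V}{\lambda q}\le\frac V2 .
\]
So the inner induction gives $q^{-1}u(A,R)\le\frac12Vw(R)$.

Now apply Lemma~\ref{lem:exchange}. Its term $D=\emptyset$ is $u(A+a,R)-q^{-1}u(A,R)$. Every other $D$ is a nonempty subset of $R\sm H\subseteq R\sm Y$. By \eqref{eq:push2} for the states $(A+a,L)$ and $(A,L)$, the corresponding bracket is a difference of two numbers in $[0,\,z(z/K)^{|D|}Vw(R)]$. Hence, by Lemma~\ref{lem:count},
\[
u(A+a,R)\le\tfrac12Vw(R)+z\,Vw(R)\sum_{\emptyset\ne D\subseteq R\sm H}|b_{H,a}(D)|\,(z/K)^{|D|}\le Vw(R).
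\]
This proves (b), and completes the proof of Proposition~\ref{prop:main}.\qed

\subsection{Proofs of Theorems~\ref{thm:flow} and~\ref{thm:matroid}}\label{sec:deduce}

Assume \eqref{eq:param}. Let $M$ be a loopless matroid whose simple minors $N$ all satisfy $|E(N)|\le d\,r(N)$. We claim that
\begin{equation}\label{eq:final}
\chi_M(q)\ge(1-z)^{|E(M)|}\,q^{r(M)}.
\end{equation}
Use induction on $|E(M)|$; the empty matroid is trivial. Simplification preserves $\chi_M$ and $r(M)$, so we may assume that $M$ is simple. Then $|E(M)|\le d\,r(M)$. Every proper minor either has a loop, and so has zero characteristic polynomial, or satisfies \eqref{eq:final}. Thus Proposition~\ref{prop:main} applies. Together with \eqref{eq:final} for $M|Y$, it gives \eqref{eq:final} for $M$.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Minors of cographic matroids are cographic. A simple cographic matroid is $M^*(G')$ for a connected graph $G'$ with no edge-cut of size $1$ or $2$. If $G'$ has $n'$ vertices and $m'$ edges, then either $n'=1$ or $3n'\le2m'$. In both cases the rank $m'-n'+1$ is at least $m'/3$. So we may take $d=3$.

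Choose $c=15$, $z=1/20$ and $K=3.1$. Then
\[
K^4z(1-z)>4.38>4.18>(1+2z)^{15},\qquad 2K^c/z=40\cdot3.1^{15}<9.4\cdot10^8 .
\]
Cubing the first inequality shows that \eqref{eq:param} holds for $q\ge10^9$. Now apply \eqref{eq:final} to $M^*(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
For (i), choose $c=2d$, $z=1/(4d)$ and $K=15d$. Then
\[
Kz(1-z)\ge 45/16>\exp(1)>(1+2z)^{c},\qquad 2K^c/z=8d\,(15d)^{2d}\le(15d)^{2d+1}.
\]
So \eqref{eq:param} holds and \eqref{eq:final} applies.

For (ii), the condition is necessary because $\chi_{U_{2,\ell}}(\ell-1)=0$ and $\chi_{M(K_n)}(n-1)=0$. For sufficiency we use the Growth Rate Theorem \cite{GKW}, whose linear case is due to Geelen and Whittle \cite{GW}. It implies that if a minor-closed class contains neither all simple rank-$2$ matroids nor all graphic matroids, then there is a constant $d$ with $|E(N)|\le d\,r(N)$ for all its simple members $N$. Now apply (i).
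\end{proof}

\section{The lower bound}\label{sec:lower}

We show that the sums $S_g(q)$, suitably normalized, are the coefficients in the asymptotic expansion of an integral of $\Ai^q$, where $\Ai$ is the Airy function. When $q$ is not an integer, $\Ai^q$ has a branch point at the largest zero of $\Ai$. For $2<q<4+2\sqrt2$, this branch point determines the signs of the late coefficients.

The strategy comes from physics. Sums of Potts partition functions over cubic graphs are treated as Feynman expansions in \cite{JP}. The large-order behaviour of the cubic Potts field theory in the percolation limit was studied in \cite{HRW}. We extract coefficients by a dispersion relation, as in \cite{BW}. The proofs below do not rely on these works.

\subsection{An Airy integral}

Let $\omega=e^{2\pi i/3}$. We use the following standard facts \cite[Chapter 9]{DLMF}.
\begin{enumerate}
\item[(A1)] $\Ai$ is entire, and its zeros are simple, real and negative. If $x_1$ is the largest zero, then $\Ai>0$ on $(x_1,\infty)$.
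\item[(A2)] $\Ai(w^2)=(4\pi w)^{-1/2}e^{-2w^3/3}\,U(w)$, where $U$ has an asymptotic expansion $1+\sum_{j\ge1}u_jw^{-3j}$ as $w\to\infty$, uniformly in each sector $|\arg w|\le\pi/2-\varepsilon$. Also $|\Ai(w^2)|\le C\exp(-\frac23\Re w^3)$ whenever $\Re w\ge0$.
\item[(A3)] $e^{\pi i/6}\Ai(\omega x)-e^{-\pi i/6}\Ai(\omega^{-1}x)=i\Ai(x)$.
\item[(A4)] $\Ai(x)=\frac1{2\pi}\int_{\mathbb R+i\eta}\exp(ih^3/3+ixh)\,dh$ for every $\eta>0$.
\end{enumerate}

Fix a real $q>0$. Constants below may depend on $q$. By (A1), there is a holomorphic branch $\Ai(x)^q$ on $\mathbb C\sm(-\infty,x_1]$ that is positive on $(x_1,\infty)$. On $(-\infty,x_1]$ we use its limit from the upper half-plane. For $\Re s>0$ define
\begin{equation}\label{eq:J}
J(s)=\sqrt q\,(4\pi s)^{(q-1)/2}\,e^{-qs^3/3}\int_{-\infty}^{\infty}e^{qsx}\Ai(x)^q\,dx .
\end{equation}
By (A2), the integral converges and $J$ is holomorphic.

\begin{lemma}\label{lem:exp}
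As $s\to\infty$, uniformly for $0\le\arg s\le\pi/3$, we have the asymptotic expansion
\[
J(s)\sim\sum_{g\ge0}a_g\,s^{-3g},\qquad a_g=\frac{(-1)^gS_g(q)}{(2g)!\,(72q)^g}.
\]
\end{lemma}

\begin{proof}
We first show that an expansion of this shape exists, and that each coefficient is a fixed Laurent polynomial in $q$. We then identify the coefficients when $q$ is an integer.

\smallskip\emph{Existence.}
Write $s=\sigma+i\tau$, so that $\sigma\ge|s|/2$ and $\tau\ge0$. Substitute $x=w^2$, so that $w$ runs from $i\infty$ to $0$ to $+\infty$. By Cauchy's theorem and (A2), we may instead let $w$ run from $i\infty$ down to $i\tau$, and then horizontally to $i\tau+\infty$. Put $v=w-s$. By (A2),
\[
\bigl|e^{q(sx-s^3/3)}\Ai(x)^q\bigr|\le C^qe^{q\Re f},
\qquad f=sw^2-\tfrac23w^3-\tfrac13s^3=-sv^2-\tfrac23v^3 .
\]
On the vertical part, $w=iy$ with $y\ge\tau$, and $\Re f=-\sigma^3/3-\sigma(y^2-\tau^2)$. On the horizontal part, $v$ is real with $v\ge-\sigma$, and $\Re f\le-\sigma v^2/3$. So, up to an error smaller than every power of $1/|s|$, only the real segment $|v|\le|s|^{-2/5}$ contributes. By (A2), its contribution to $J(s)$ is
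\[
\Bigl(\frac{qs}\pi\Bigr)^{1/2}\int_{|v|\le|s|^{-2/5}}e^{-qsv^2}\,e^{-2qv^3/3}\,(1+v/s)^{1-q/2}\,U(s+v)^q\,dv .
\]
Expand the last three factors to any fixed order in the small quantities $v^3$, $v/s$ and $s^{-3}$. The coefficient of each monomial $v^{3j}(v/s)^ks^{-3l}$ is a polynomial in $q$. The integral of this monomial over $\mathbb R$ against $(qs/\pi)^{1/2}e^{-qsv^2}$ is zero if $j+k$ is odd. Otherwise it is a numerical constant times
\[
q^{-(3j+k)/2}\,s^{-3(l+(j+k)/2)} .
\]
The remainders are bounded by the corresponding absolute Gaussian moments, uniformly in the sector, because $\sigma\ge|s|/2$. Only finitely many monomials contribute to each power of $s$. This proves the first assertion.

\smallskip\emph{Identification.}
Since $a_g$ is also a Laurent polynomial in $q$, we may now assume that $q\ge2$ is an integer and $s>0$. Let $t=(2s)^{-3/2}$, let $X$ be a standard normal variable, and put $\varphi(y)=\mathbb E\exp(iyX+itX^3/3)$. Substituting $X=h-i/(2t)$ in the Gaussian integral removes the quadratic term, and (A4) gives
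\[
\varphi(y)=(4\pi s)^{1/2}\,e^{sx-s^3/3}\Ai(x),\qquad x=s^2+\sqrt{2s}\,y .
\]
Hence $J(s)=\sqrt{q/2\pi}\int_{\mathbb R}\varphi(y)^q\,dy$. Let $X_1,\dots,X_q$ be independent copies of $X$. Their sum has density $(2\pi q)^{-1/2}$ at $0$, so Fourier inversion gives
\[
J(s)=\mathbb E\Bigl[\exp\Bigl(\frac{it}3\sum_jX_j^3\Bigr)\Bigm|\sum_jX_j=0\Bigr]=\mathbb E\,e^{itp/3},
\qquad p=\sum_{j=1}^q\xi_j^3 .
\]
Here $(\xi_j)$ is a centred Gaussian vector with covariances $\delta_{jk}-1/q$. The odd moments of $p$ vanish. By Wick's formula,
\begin{align*}
\mathbb E\,p^{2g}
&=\sum_{\text{pairings }G}\ \sum_{\gamma:V(G)\to\{1,\dots,q\}}\ \prod_{uv\in E(G)}\Bigl(\delta_{\gamma(u)\gamma(v)}-\frac1q\Bigr)\\
&=\sum_{\text{pairings }G}\ \sum_{A\subseteq E(G)}(-1/q)^{3g-|A|}\,q^{k(A)}
\ =\ q^{-g}S_g(q).
\end{align*}
Since $(t/3)^2=1/(72s^3)$, the Taylor expansion of $\mathbb E\,e^{itp/3}$ at $t=0$ is the stated series.
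\end{proof}

\subsection{The two boundary rays}

Every term $a_gs^{-3g}$ is real on both boundary rays of the sector. We now estimate the small imaginary part of $J$ on each ray.

\begin{lemma}\label{lem:rays}
Let $q>2$ be a non-integer, and put $\kappa=4(q-1)/(q-2)^2$. As $\rho\to+\infty$,
\begin{align}
\Im J(\rho)&\sim C_q\sin(\pi q)\,\rho^{-(q+3)/2}\exp\bigl(-q\rho^3/3+qx_1\rho\bigr)\quad\text{for some }C_q>0,\label{eq:ray0}\\
\bigl|\Im J(\rho e^{\pi i/3})\bigr|&\le\exp\bigl(-\kappa q\rho^3/3+O(\rho^2)\bigr).\label{eq:ray1}
\end{align}
\end{lemma}

\begin{proof}
On the real line, $\Im(\Ai(x)^q)$ is bounded and vanishes for $x\ge x_1$. As $x\uparrow x_1$, it is asymptotic to $\sin(\pi q)\Ai'(x_1)^q(x_1-x)^q$, where $\Ai'(x_1)>0$. Therefore
\[
\Im\int_{\mathbb R}e^{q\rho x}\Ai(x)^q\,dx\sim\sin(\pi q)\,\Ai'(x_1)^q\,\Gamma(q+1)\,(q\rho)^{-q-1}e^{qx_1\rho},
\]
which gives \eqref{eq:ray0}.

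Now let $s=\rho e^{\pi i/3}$ and $T=(q\rho/(q-2))^3$. Let $\mathcal C$ be the curve $X=(T+iy)^{2/3}$, with $y$ running from $+\infty$ to $-\infty$. It lies in the sector $|\arg X|<\pi/3$. In that sector define
\[
B_\pm(X)=e^{\pm\pi i/6}\Ai(\omega^{\pm1}X),\qquad B_\pm^q(X)=e^{\pm\pi iq/6}\Ai(\omega^{\pm1}X)^q .
\]

We move the contour in \eqref{eq:J} from $\mathbb R$ to $\omega\mathcal C$. The region between these curves is the part of the upper half-plane where $\Re x^{3/2}\ge-T$. By (A2), the integrand decays exponentially at infinity in this region. Indeed, for $0\le\arg x\le\pi/4$ the Airy factor decays faster than exponentially. For $\pi/4\le\arg x\le\pi$ it is bounded in the region, and $\Re(sx)\le-\rho|x|/4$. So the move is justified. Substituting $x=\omega X$ gives
\[
J(s)=i\Lambda\int_{\mathcal C}e^{-q\rho X}B_+^q(X)\,dX,\qquad \Lambda=\sqrt q\,(4\pi\rho)^{(q-1)/2}e^{q\rho^3/3}.
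\]
Complex conjugation reverses $\mathcal C$, and $\overline{B_+^q(X)}=B_-^q(\overline X)$. Hence
\begin{equation}\label{eq:jump}
2\Im J(s)=\Lambda\int_{\mathcal C}e^{-q\rho X}\bigl(B_+^q(X)-B_-^q(X)\bigr)\,dX .
\end{equation}

On the upper half of $\mathcal C$, the expansion in (A2) applies uniformly to both $\Ai(X)$ and $\Ai(\omega^{-1}X)$. As $\Re X^{3/2}=T$, it gives $B_-=O(e^{2T/3})$ and $\Ai/B_-=O(e^{-4T/3})$ there. By (A3),
\[
B_+/B_-=1+i\Ai/B_-=1+O(e^{-4T/3}).
\]
For large $T$, the ratio $B_+^q/B_-^q$ is the principal $q$th power of this quantity. This holds at the real point $X=T^{2/3}$ by (A2), and along the half-curve by continuity. It follows that
\[
B_+^q-B_-^q=O\bigl(e^{2(q-2)T/3}\bigr)
\]
on the upper half of $\mathcal C$. By conjugation the same holds on the lower half.

On $\mathcal C$ we have $\Re X\ge T^{2/3}$, since $\Re(T+iy)^{2/3}$ increases with $|y|$. We also have $\Re X\ge|y|^{2/3}/2$ and $|dX|\le|y|^{-1/3}|dy|$. So $\int_{\mathcal C}e^{-\Re X}|dX|=O(1)$, and
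\[
\int_{\mathcal C}|e^{-q\rho X}|\,|dX|=O\bigl(e^{-(q\rho-1)T^{2/3}}\bigr).
\]
Since $q\rho T^{2/3}=(q-2)T$, equation \eqref{eq:jump} now gives
\[
|\Im J(s)|\le\exp\Bigl(\frac{q\rho^3}3-\frac{(q-2)T}3+O(\rho^2)\Bigr)
=\exp\Bigl(-\frac{q\rho^3}3\Bigl(\frac{q^2}{(q-2)^2}-1\Bigr)+O(\rho^2)\Bigr).
\]
This is \eqref{eq:ray1}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}(i)}

For $q>2$, the inequality $\kappa>1$ is equivalent to $q^2-8q+8<0$, that is, to $q<4+2\sqrt2$. So by Lemma~\ref{lem:rays} there is $\rho_0\ge1$ such that, for all $\rho\ge\rho_0$,
\begin{equation}\label{eq:dom}
\sin(\pi q)\,\Im J(\rho)>0
\qquad\text{and}\qquad
|\Im J(\rho e^{\pi i/3})|\le\tfrac12|\Im J(\rho)| .
\end{equation}

Apply Cauchy's theorem to $J(s)s^{3g-1}$ on the region $\rho_0\le|s|\le R$, $0\le\arg s\le\pi/3$, and take imaginary parts. On the outer arc use Lemma~\ref{lem:exp}. Each term $a_js^{3(g-j)-1}$ with $j<g$ has a real integral, because $a_j$ is real and $s^3$ is real at both ends of the arc. The term $a_g/s$ contributes $i\pi a_g/3$, and the remainder contributes $O(R^{-3})$. Letting $R\to\infty$ with $g$ fixed, we obtain
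\[
\frac\pi3\,a_g=\Im\int_{\substack{|s|=\rho_0\\ 0\le\arg s\le\pi/3}}J(s)s^{3g-1}\,ds
-\int_{\rho_0}^\infty\Bigl(\Im J(\rho)-(-1)^g\Im J(\rho e^{\pi i/3})\Bigr)\rho^{3g-1}\,d\rho ,
\]
where the arc is oriented anticlockwise.

The first term is $O(\rho_0^{3g})$, with a constant independent of $g$. By \eqref{eq:dom}, the last integrand has the sign of $\sin(\pi q)$ throughout. The range $2\rho_0\le\rho\le3\rho_0$ alone shows that its integral has absolute value at least $c(2\rho_0)^{3g}$, with $c>0$ independent of $g$. Hence $\sin(\pi q)\,a_g<0$ for all large $g$. By the formula for $a_g$, this says that $(-1)^{g+1}\sin(\pi q)S_g(q)>0$.

In particular, $S_g(q)<0$ for all large $g$ of one parity. So some cubic graph $G$ has $F(G,q)<0$. Take one with the fewest vertices. It is connected and bridgeless. A $2$-edge-cut would give the standard factorization $F(G,q)=F(G_1,q)F(G_2,q)/(q-1)$, with smaller cubic graphs $G_1$ and $G_2$ (see \cite[Section 2]{Dong}). This contradicts minimality, so $G$ is $3$-edge-connected. Finally, $G$ is not the triple edge, whose flow polynomial $(q-1)(q-2)$ is positive. Every other $3$-edge-connected cubic graph is simple and $3$-connected.\qed

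\subsection{Proof of Theorem~\ref{thm:lower}(ii)}

Thomassen \cite{Tho} proved that chromatic roots of planar graphs are dense in $[32/27,3]$. By duality, so are flow roots. It remains to find a flow root in any given open interval $I\subseteq(2,4+2\sqrt2)$. We turn a negative value into a nearby root by a series construction, in the spirit of \cite{Tho,GJ}.

Let $H$ be a graph with two distinct terminals, and let $H^+$ be $H$ with a new edge joining them. Put
\[
N(H)=\frac{F(H^+,q)}{q-1},\qquad \theta(H)=\frac{F(H,q)}{N(H)} .
\]
For a prime $q$, consider the nowhere-zero $\mathbb Z_q$-valued edge functions on $H$ that are conserved away from the terminals. Exactly $F(H,q)$ of them carry net flow $0$ between the terminals. By scaling, exactly $N(H)$ of them carry any given nonzero net flow. Join $H_1,\dots,H_k$ terminal to terminal in a ring. Since the same net flow passes through each piece, the resulting graph has flow polynomial
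\begin{equation}\label{eq:ring}
(q-1)\prod_iN(H_i)+\prod_iF(H_i,q)=\Bigl(q-1+\prod_i\theta(H_i)\Bigr)\prod_iN(H_i).
\end{equation}
The left side is the correct count for all primes $q$, so it is correct as a polynomial.

Choose a non-integer $q_0\in I$. By part (i), there is a graph $G$ with $F(G,q_0)<0$; take one with the fewest edges. It has no loops or bridges. Let $e$ be an edge of $G$, and let $H=G-e$, with the ends of $e$ as terminals. By minimality,
\[
F(H,q_0)=F(G/e,q_0)-F(G,q_0)>0 .
\]
So $N(H)<0$ and $\theta(H)<0$ on some open interval $I'\subseteq I$ containing $q_0$.

For the double edge and the triple edge, $N$ equals $q-2$ and $q^2-3q+3$ respectively. Both are positive for $q>2$, and the corresponding ratios are
\[
\theta_2=\frac{q-1}{q-2}>1,\qquad \theta_3=\frac{q^2-3q+2}{q^2-3q+3}\in(0,1).
\]
The function $\psi=\log\theta_2/\log(1/\theta_3)$ is positive and analytic on $(2,\infty)$, and tends to infinity with $q$. So it is not constant on $I'$. Choose $q_1,q_2\in I'$ and positive integers $j,l$ with $\psi(q_1)<l/j<\psi(q_2)$. Then $\theta_2^j\theta_3^l$ is less than $1$ at $q_1$ and greater than $1$ at $q_2$.

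Form a ring from $H$, $nj$ double edges and $nl$ triple edges. For large $n$, the factor
\[
q-1+\theta(H)\,(\theta_2^j\theta_3^l)^n
\]
in \eqref{eq:ring} is positive at $q_1$ and negative at $q_2$. The other factors do not vanish on $I'$. So the flow polynomial of the ring is not identically zero, which means the ring is bridgeless, and it has a root between $q_1$ and $q_2$.\qed

\end{document}
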